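\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}\newcommand\PP{\mathbb{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cP{\mathcal{P}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\osc{\operatorname{osc}}
\newcommand\av[1]{\langle #1\rangle}

\begin{document}

\title[Krylov--Safonov estimates with supercritical drift]{Krylov--Safonov estimates for singular nonlocal operators with supercritical drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

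\begin{abstract}
We study equations in nondivergence form defined by a drift and by a symmetric stable operator of order $2s\in(0,2]$. The spectral measure is only a measurable function of the point. It may be singular, and it may be carried by a subspace, the other directions being reached through the drift. The drift may have higher order than the diffusion. We prove a maximum principle of Aleksandrov--Bakelman--Pucci type and an interior H\"older estimate, with no continuity or smallness assumption on the diffusion coefficients. For $s=1$ this includes the Krylov--Safonov estimate for kinetic Fokker--Planck equations. The proof replaces convex envelopes by an entropy inequality for the Green's measure. An example shows that the maximum principle fails if the coefficients may also depend on the length of the jump.
\end{abstract}

\subjclass[2020]{Primary 35B65, 35R09; secondary 35H10, 60G52}
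\keywords{Supercritical drift, stable operators, measurable coefficients, Krylov estimate, kinetic equations, Fisher information}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this article is the operator
\begin{equation}
\label{eq:P}
\cP u:=\partial_tu+\nu(t,x)\cdot\nabla u+L_{a(t,x)}u,\qquad (t,x)\in\RR\times\RR^n,
\end{equation}
where $L_a$ is a diffusion of order $2s$ with rough coefficients, and the drift $\nu$ is not a lower order term. Time is oriented as in a backward Kolmogorov equation.

Fix $s\in(0,1]$, constants $0<\lambda\le\Lambda$, and an orthogonal splitting $\RR^n=V_0\oplus\dots\oplus V_k$ with $k\ge0$. The diffusion acts along $V:=V_0$. Let $\cA$ be the set of non-negative measures $a$ on the unit sphere $S$ of $V$ such that
\begin{equation}
\label{eq:A}
a(S)\le\Lambda,\qquad \int_S(\theta\cdot e)^2\,a(d\theta)\ge\lambda\quad\forall e\in S.
\end{equation}
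We assume that $\cA$ is not empty. For $a\in\cA$ and $s<1$ we set
\[
L_au(x):=\int_S\int_0^\infty\big(u(x+\rho\theta)+u(x-\rho\theta)-2u(x)\big)\frac{d\rho}{\rho^{1+2s}}\,a(d\theta).
\]
For $s=1$ we set $L_au:=\tr(AD^2u)$, where $A=\int_S\theta\otimes\theta\,a(d\theta)$. Our hypotheses are the following.
\begin{enumerate}
\item[(H1)] The map $a:\RR^{n+1}\to\cA$ is Borel measurable.
\item[(H2)] The drift is $\nu(t,x)=Bx+b(t,x)$. The matrix $B$ satisfies $BV_i=V_{i+1}$ for $i<k$, and $BV_k=0$. The field $b:\RR^{n+1}\to V$ is bounded and continuous, and
\[
|b(t,0)|\le\Lambda,\qquad |b(t,x)-b(t,y)|\le\Lambda|x-y|^\alpha,
\]
for some $\alpha\in[0,1]$ with $\alpha>1-2s$.
\end{enumerate}
A constant is \emph{universal} if it depends only on $s,\alpha,\lambda,\Lambda$, the splitting and $B$. When $s>1/2$ we may take $\alpha=0$, and then no modulus of continuity of $b$ enters the estimates.

Three examples show the scope of these hypotheses. If $k=0$, then $B=0$ and $V=\RR^n$, and a multiple of surface measure gives the fractional Laplacian with drift, which is supercritical for $s<1/2$. Atomic measures give operators such as
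\begin{equation}
\label{eq:cyl}
\partial_t+\nu\cdot\nabla-\sum_{j=1}^na_j(t,x)(-\partial_j^2)^s,
\end{equation}
and the generators of equations $dX=\nu\,dt+\sigma(X)\,dZ$, where $Z$ has independent symmetric stable coordinates and $\sigma$, $\sigma^{-1}$ are bounded and measurable. With $k=1$ and $s=1$ we obtain the kinetic operator
\begin{equation}
\label{eq:kin}
\partial_t+v\cdot\nabla_x+a^{ij}(t,x,v)\partial_{v_i}\partial_{v_j}+b\cdot\nabla_v .
\end{equation}

Epstein and Pop \cite{EP} showed that, for $s<1/2$ and a smooth non-vanishing drift, solutions of $(-\Delta)^su+\nu\cdot\nabla u=f$ gain $2s$ Sobolev derivatives, although the operator is not elliptic. Their parametrix needs smooth coefficients. Nonlinear equations and stochastic control call for estimates that do not see the regularity of the diffusion coefficients. For uniformly parabolic operators of second order, these are the estimates of Krylov and Safonov \cite{KS}. They rest on the Aleksandrov--Bakelman--Pucci (ABP) maximum principle, whose proof by convex envelopes does not adapt to \eqref{eq:cyl} or \eqref{eq:kin}. We prove both estimates for all operators \eqref{eq:P}.

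Let $\cB_R$ be the Euclidean ball of radius $R$ about the origin. Let $C_b^2$ be the space of bounded functions on $\RR^{n+1}$ with bounded, uniformly continuous derivatives up to order two. The assumption $u\in C_b^2$ below is only qualitative.

\begin{thm}[Local regularity of solutions]
\label{thm:Holder}
Assume (H1) and (H2). There are universal constants $\gamma>0$, $q<\infty$ and $C$ such that, if $u\in C_b^2$ satisfies $\cP u=f$ a.e.\ in $\Omega=(-1,1)\times\cB_1$, then
\[
\|u\|_{C^\gamma((-1/2,1/2)\times\cB_{1/2})}\le C\big(\|u\|_{L^\infty(\RR^{n+1})}+\|f\|_{L^q(\Omega)}\big).
\]
\end{thm}

\begin{thm}[Maximum principle]
\label{thm:ABP}
Assume (H1) and (H2). There are universal constants $q<\infty$ and $C$ such that, if $\Omega\subset(0,1)\times\RR^n$ is bounded and open, and $u\in C_b^2$ satisfies $\cP u\ge-f$ a.e.\ in $\Omega$, then
\[
\sup_\Omega u\le\sup_{((0,1]\times\RR^n)\setminus\Omega}u+C\|f^+\|_{L^q(\Omega)}.
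\]
If $u$, $f$, $a$ and $b$ do not depend on $t$, and $\cP u\ge -f$ a.e.\ in an open set $U\subset\cB_1$, then $\sup_Uu\le\sup_{\RR^n\setminus U}u+C\|f^+\|_{L^q(U)}$.
\end{thm}

Both theorems follow from estimates for the associated processes. A \emph{trajectory} started at $(t_0,x_0)$ is a solution of the martingale problem for $\cP$. That is, it is a c\`adl\`ag process $(X_t)_{t\ge t_0}$ with $X_{t_0}=x_0$ such that
\begin{equation}
\label{eq:MP}
\phi(t,X_t)-\int_{t_0}^t\cP\phi(t',X_{t'})\,dt'
\end{equation}
is a martingale for each $\phi\in C_c^2(\RR^{n+1})$. We assume neither uniqueness nor the Markov property. The \emph{Green's measure} of the trajectory is
\[
\cG(E):=\EE\int_{t_0}^\infty 1_E(t,X_t)\,dt .
\]

\begin{thm}[Estimates for trajectories]
\label{thm:Green}
Assume (H1) and (H2).
\begin{enumerate}
\item[(a)] There is a universal $q_0$ such that, for $q>q_0$, every trajectory satisfies
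\[
\int|f|\,d\cG\le C_q\|f\|_{L^q(\RR^{n+1})}
\]
for all Borel functions $f$ supported in a time slab of length one. The constant $C_q$ depends only on $q$ and the universal data.
\item[(b)] For each $\delta>0$ there is $c_\delta>0$, depending only on $\delta$ and the universal data, with the following property. If the trajectory starts in $[-1,1]\times\overline{\cB}_1$, and $E\subset(2,3)\times\cB_1$ is open with $|E|\ge\delta$, then $(t,X_t)$ visits $E$ with probability at least $c_\delta$.
\end{enumerate}
\end{thm}

\begin{rmk}[Hypotheses and limitations]
Theorem \ref{thm:ABP} is false if the coefficients may depend on the length $\rho$ of the jump, even in dimension one and arbitrarily close to the fractional Laplacian (Proposition \ref{prop:counter}). Theorem \ref{thm:Holder} is false for drifts in $C^\alpha$ with $\alpha<1-2s$ \cite{SVZ}. We do not treat the endpoint $\alpha=1-2s$. The exponents $q$ and $\gamma$ are not explicit, and we do not claim that the constants stay bounded as $s\uparrow1$.
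\end{rmk}

\subsection{Comparison with previous research}
For the fractional Laplacian with supercritical drift, Silvestre \cite{S12} proved H\"older estimates under the critical assumption $\nu\in C^{1-2s}$. Schauder estimates for drifts in $C^\alpha$ with $\alpha>1-2s$, which cover singular stable operators, are in \cite{CMP,LZ}. They require the diffusion to be constant or regular in $x$.

For measurable coefficients, the H\"older estimates of Bass and Levin \cite{BL}, Caffarelli and Silvestre \cite{CS}, and Schwab and Silvestre \cite{SS} require the kernel to be bounded below on a set of positive measure at each scale. A single jump can then reach a large set. Those kernels may depend on the length of the jump, so these results are not contained in ours. Bass and Chen \cite{BC} treated $dX=\sigma(X)\,dZ$ with $\sigma$ continuous, and showed that the Harnack inequality fails in this setting. Singular kernels in divergence form are treated in \cite{CK}. Guillen and Schwab \cite{GS} proved an ABP estimate for kernels whose angular part is a quadratic form, and raised the question for wider classes. As far as we know, Theorems \ref{thm:Holder} and \ref{thm:ABP} are new for \eqref{eq:cyl} even when $\nu=0$.

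For kinetic equations in divergence form, H\"older estimates are proved in \cite{WZ,GIMV}. Imbert and Silvestre \cite{IS} proved them for nonlocal kinetic equations whose kernels satisfy cancellation conditions. In nondivergence form, Abedin and Tralli \cite{AT} obtained a Harnack inequality under a condition of Cordes--Landis type. The H\"older estimate for \eqref{eq:kin} with arbitrary measurable, uniformly elliptic coefficients is posed as an open problem in \cite{S22}. Theorem \ref{thm:Holder} gives this estimate. We do not know of an earlier proof.

Our method draws on several known ideas. De Philippis and Rindler \cite{DR} proved absolute continuity of measures satisfying a differential constraint, using that the coefficients are asymptotically constant at almost every point of the measure itself. Our argument can be read as a quantitative form of this principle. Its sum over scales recalls the characterization of $A_\infty$ weights in \cite{FKP}. Testing a Fokker--Planck equation with the logarithm of the density is a classical device \cite{BKR}, and our twisted covariance is borrowed from hypocoercivity \cite{V}. The improvement of integrability is in the spirit of \cite{FS}, and the covering argument is a variant of the one in \cite{KS}.

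\subsection{Outline of the article}
We observe $X_t$ through Gaussian noise of size $r$. The entropy of the noisy position increases in time at a rate comparable to its Fisher information, up to an error. The error measures how much more one learns about the coefficients when $r$ is halved. A random variable with finitely many values contains a bounded amount of information, so these errors have a bounded sum over all scales. This is why no continuity is needed.

We prove the resulting inequality for $s=1$ in \S\ref{sec:first}, and for $s<1$ in \S\ref{sec:second}. In \S\ref{sec:Green} we deduce an $L\log L$ bound for the Green's measure, and then Theorem \ref{thm:Green}. Theorems \ref{thm:Holder} and \ref{thm:ABP} are proved in \S\ref{sec:reg}. The appendix contains the counterexample.

\subsection{Notations and conventions}
The letters $c,C$ denote positive universal constants, which may change from line to line. We write $\Pi$ for the orthogonal projection onto $V$, and $\nabla_V=\Pi\nabla$. Let $\Phi(y)=-y\log y$. The entropy of a random vector $Y$ with density $F$ is $h(Y)=\int\Phi(F)$. Conditional entropy is $h(Y|\Theta)$, and mutual information is $I(Y;\Theta)=h(Y)-h(Y|\Theta)$.

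We use three standard facts about trajectories; see \cite[Chapter 4]{EK} and \cite[Chapter 6]{SV}.
\begin{enumerate}
\item[(M1)] Conditioned on the past at a finite stopping time $\tau$, the future of a trajectory is almost surely a trajectory started at $(\tau,X_\tau)$.
\item[(M2)] The process \eqref{eq:MP} is a local martingale if $\phi$ is $C^2$, has bounded second derivatives, and grows at most like $|x|^s$. The components of $X$ orthogonal to $V$ satisfy $\frac{d}{dt}(X_t-\Pi X_t)=BX_t$.
\item[(M3)] If $a$ is weakly continuous, there is a trajectory started at each point \cite[Theorem 4.5.4]{EK}.
\end{enumerate}
The function $\ell(x)=(1+|x|^2)^{s/2}$ satisfies $\cP\ell\le C\ell$. This excludes explosion in (M3). It also gives, for $|x_0|\le1$ and $t_0\le t\le t_0+4$,
\begin{equation}
\label{eq:moment}
\EE\,\ell(X_t)\le C,\qquad \PP\Big(\sup_{[t_0,t_0+4]}|X|\ge R\Big)\le CR^{-s}.
\end{equation}

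\section{A first entropy inequality}
\label{sec:first}
This section and the next concern a single random vector, and involve no evolution in time. They contain a parameter $\kappa\in(0,1]$, to be fixed in \S\ref{sec:Green}. The constants $c,C$ in these two sections do not depend on $\kappa$.

\subsection{Gaussian regularization}
Let $N$ and $\Sigma_r$, for $r>0$, be the matrices equal to $1+2si$ and to $\kappa^{-i}r^{1+2si}$ on $V_i$, respectively. Define
\[
M(u):=e^{-uB}\Pi e^{-uB^T},\qquad \Gamma:=\int_0^\infty e^{-u}M(u)\,du,\qquad \Gamma_r:=\Sigma_r\Gamma\Sigma_r .
\]

\begin{lem}[Properties of the covariance]
\label{lem:cov}
The matrices $\Gamma$ and $\Gamma':=N\Gamma+\Gamma N$ are positive definite, and $r\partial_r\Gamma_r=\Sigma_r\Gamma'\Sigma_r$. There is a universal $K_0$ with $\Gamma_{K_0r}\ge\Gamma_r+r^2\Pi$. For every symmetric matrix $J$,
\begin{equation}
\label{eq:twist}
-r^{2s}\tr(B\Gamma_rJ)=\frac\kappa2\tr\big((\Gamma-\Pi)\Sigma_rJ\Sigma_r\big).
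\end{equation}
\end{lem}

\begin{proof}
The spaces $B^iV$ span $\RR^n$, so no non-zero vector lies in the kernel of all the matrices $M(u)$. Hence $\Gamma>0$. The $V_i$-component of $e^{-uB}\Pi$ is homogeneous of degree $i$ in $u$. Therefore $NM+MN=2M+2suM'$, and an integration by parts gives
\[
\Gamma'=\int_0^\infty(2-2s+2su)e^{-u}M(u)\,du>0 .
\]
Since $r\partial_r\Sigma_r=N\Sigma_r$, we have $r\partial_r\Gamma_r=\Sigma_r\Gamma'\Sigma_r\ge cr^2\Pi$, which gives $K_0$. Finally, $BM+MB^T=-M'$ implies $B\Gamma+\Gamma B^T=\Pi-\Gamma$. Together with $B\Sigma_r=\kappa r^{-2s}\Sigma_rB$, this gives \eqref{eq:twist}.
\end{proof}

Let $X$ be a random vector with $\EE\log(2+|X|)<\infty$. Let $Z_r$ be a centered Gaussian vector with covariance $\Gamma_r$ and density $g_r$, independent of all other variables. We set $Y_r=X+Z_r$, and denote its density by $F$.

We record an integrability property. The function $F$ is bounded. If $\pi(X)$ is the probability of the unit lattice cube containing $X$, then $F(X+z)\ge\pi(X)e^{-C'(1+|z|^2)}$. The logarithmic moment gives $\EE|\log\pi(X)|<\infty$. Hence
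\begin{equation}
\label{eq:integrable}
\EE|\log F(X+z)|\le C'(1+|z|^2),
\end{equation}
where $C'$ depends on $r$, $\kappa$ and a bound for that moment. Thus $|\log F|$ is integrable against $\EE\,g(\cdot-X)$ whenever $g$ has Gaussian decay. This justifies the differentiations and integrations by parts below.

A \emph{label} is a random variable $\Theta$ with finitely many values, jointly distributed with $X$. We put $F_\theta(y)=\EE[g_r(y-X);\Theta=\theta]$, so that $F=\sum_\theta F_\theta$. The Fisher information matrices are
\[
J(r):=\int\frac{\nabla F\otimes\nabla F}{F},\qquad J^\Theta(r):=\sum_\theta\int\frac{\nabla F_\theta\otimes\nabla F_\theta}{F_\theta}.
\]
Expanding the square shows that
\begin{equation}
\label{eq:excess}
J^\Theta-J=\sum_\theta\int F_\theta\,\nabla\log\frac{F_\theta}F\otimes\nabla\log\frac{F_\theta}F\ge0 .
\end{equation}
Fisher information is convex, so it decreases under convolution, and $J^\Theta\le\Gamma_r^{-1}$. We normalize by
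\[
D(r):=\tr(\Sigma_rJ\Sigma_r),\qquad D_V(r):=r^2\tr(\Pi J),\qquad D^\Theta(r):=\tr(\Sigma_rJ^\Theta\Sigma_r).
\]
Then $0\le D_V\le D\le D^\Theta\le C$, and $r^2\tr(\Pi(J^\Theta-J))\le D^\Theta-D$. We fix $r_0\in(0,1)$, and sum over scales with the notation
\[
\av{Q}:=\int_{r_0}^1Q(r)\,\frac{dr}r,\qquad \cD:=\av{D},\qquad \cD_V:=\av{D_V}.
\]
No constant will depend on $r_0$ or on the law of $X$.

\begin{lem}[The cost of a label]
\label{lem:cost}
We have $h(Y_1)-h(Y_{r_0})\le C\cD$. If $\Theta$ is a label with at most $e^p$ values, and $K\ge1$, then
\begin{align}
\label{eq:cost1}
\av{(D^\Theta-D)(K\cdot)}&\le Cp,\\
\label{eq:cost2}
|\av{D(K\cdot)}-\cD|+|\av{D_V(K\cdot)}-\cD_V|&\le C\log K,\\
\label{eq:cost3}
\av{I(Y_{\cdot};\Theta)-I(Y_{K\cdot};\Theta)}&\le p\log K.
\end{align}
\end{lem}

\begin{proof}
Each $F_\theta$ solves $r\partial_rF_\theta=\frac12\dv(\Sigma_r\Gamma'\Sigma_r\nabla F_\theta)$. This gives de Bruijn's identities
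\[
r\partial_rh(Y_r)=\tfrac12\tr(\Gamma'\Sigma_rJ\Sigma_r),\qquad r\partial_rh(Y_r|\Theta)=\tfrac12\tr(\Gamma'\Sigma_rJ^\Theta\Sigma_r).
\]
The first assertion follows. Subtracting, we find $-r\partial_rI(Y_r;\Theta)\ge c(D^\Theta-D)$. Since $0\le I(Y_r;\Theta)\le p$, we obtain \eqref{eq:cost1}. For any function $Q$,
\[
\av{Q-Q(K\cdot)}=\int_{r_0}^{Kr_0}Q\,\frac{dr}r-\int_1^KQ\,\frac{dr}r .
\]
This proves \eqref{eq:cost2} and \eqref{eq:cost3}.
\end{proof}

\subsection{Second order diffusion}

\begin{lem}[Entropy production for $s=1$]
\label{lem:local}
Let $A$ be a symmetric matrix on $V$, depending measurably on $X$, with $A\ge\lambda\Pi$ and $\tr A\le\Lambda$. Set
\[
G(y):=\EE[A\,g_r(y-X)],\qquad \cJ(r):=r^2\int\dv G\cdot\nabla\log F .
\]
Then $\av{\cJ}\ge\frac\lambda2\cD_V-C$.
\end{lem}

\begin{proof}
The entries of $A$ in an orthonormal basis of $V$ lie in $[-\Lambda,\Lambda]$. Using auxiliary randomness, choose a random matrix $\Theta$ on $V$ with entries $\pm\Lambda$ and $\EE[\Theta|X]=A$. It is a label with a universally bounded number of values, and $G=\sum_\theta\theta F_\theta$. Therefore
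\[
\dv G=G\nabla\log F+\sum_\theta F_\theta\,\theta\,\nabla_V\log(F_\theta/F).
\]
Now $G\ge\lambda F\Pi$. By \eqref{eq:excess} and the Cauchy--Schwarz inequality,
\[
\cJ\ge\lambda D_V-C\sqrt{D_V(D^\Theta-D)}\ge\tfrac\lambda2D_V-C(D^\Theta-D).
\]
We conclude by \eqref{eq:cost1}.
\end{proof}

\section{A second entropy inequality}
\label{sec:second}
We now assume that $s<1$. The entropy production is no longer linear in a finite number of coefficients. We approximate the direction of the jump by labels, using finer labels for longer jumps. Throughout this section, $\sigma=\pm1$ is a fair sign independent of all other variables, and $W_\theta=\sqrt{F_\theta}$.

\subsection{Jumps determined by a label}

\begin{lem}[Comparison of two jumps]
\label{lem:two}
Let $H_0,H_1$ be $V$-valued functions of a label $\Theta$, with $|H_0|,|H_1|\le R$ and $|H_1-H_0|\le R'$. Then
\[
|h(Y_r+\sigma H_1)-h(Y_r+\sigma H_0)|\le RR'r^{-2}D^\Theta(r).
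\]
The same bound holds for the entropies conditioned on $\Theta$.
\end{lem}

\begin{proof}
Let $H_u=(1-u)H_0+uH_1$, and let $W_\theta^\pm(y)=W_\theta(y\pm H_u(\theta))$. The density of $Y_r+\sigma H_u$ is $F^u=\frac12\sum_\theta((W^-_\theta)^2+(W_\theta^+)^2)$. It satisfies $\partial_uF^u=-\dv m$, where
\[
m=\frac12\sum_\theta(H_1-H_0)(\theta)\big((W^-_\theta)^2-(W^+_\theta)^2\big).
\]
Hence $\frac{d}{du}h(Y_r+\sigma H_u)=-\int m\cdot\nabla_V\log F^u$. By the Cauchy--Schwarz inequality,
\[
\int\frac{|m|^2}{F^u}\le R'^2\sum_\theta\|W_\theta^--W_\theta^+\|_2^2\le4R^2R'^2\sum_\theta\|\nabla_VW_\theta\|_2^2=R^2R'^2\tr(\Pi J^\Theta).
\]
By convexity, $\int|\nabla_VF^u|^2/F^u\le\tr(\Pi J^\Theta)\le r^{-2}D^\Theta$. The first bound follows. For the second, apply the same computation to each conditional law and average over $\theta$.
\end{proof}

\begin{lem}[Gain of conditional entropy]
\label{lem:gain}
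Let $\Theta$ be a label with at most $e^p$ values, all in the closed unit ball of $V$. For $w>0$ put
\[
\Delta^\Theta(r,w):=h(Y_r+\sigma wr\Theta\,|\,\Theta)-h(Y_r\,|\,\Theta).
\]
Then $\Delta^\Theta\ge0$. If moreover $\EE[\Theta\otimes\Theta|X]\ge\frac\lambda{2\Lambda}\Pi$, then
\[
\int_{1/2}^1\av{\Delta^\Theta(\cdot,w)}\,dw\ge c\,\cD_V-C(1+p).
\]
\end{lem}

\begin{proof}
Fix $r$, and define
\[
\mathsf H(w)^2:=\sum_\theta\|W_\theta(\cdot+wr\theta)-W_\theta(\cdot-wr\theta)\|_2^2 .
\]
Since $\Phi''(y)=-1/y$, for $y,y'>0$ we have
\[
\Phi\Big(\frac{y+y'}2\Big)-\frac{\Phi(y)+\Phi(y')}2\ge\frac{(y-y')^2}{8\max(y,y')}\ge\frac18\big(\sqrt y-\sqrt{y'}\big)^2 .
\]
Thus $\Delta^\Theta(r,w)\ge\mathsf H(w)^2/8$. The function $\mathsf H$ is even and subadditive. For $0\le w\le1/4$, average the inequality $\mathsf H(w)\le\mathsf H(u)+\mathsf H(u+w)$ over $u\in[1/2,3/4]$. Using subadditivity once more for larger $w$, we obtain
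\begin{equation}
\label{eq:H}
\mathsf H(w)^2\le C(1+w^2)\int_{1/2}^1\Delta^\Theta(r,u)\,du,\quad\forall w\ge0 .
\end{equation}

Let $\varphi$ be the standard Gaussian density on $\RR$, and let $F'_\theta(y)=\int F_\theta(y+wr\theta)\varphi(w)\,dw$. Then
\[
r\theta\cdot\nabla F'_\theta(y)=\int_0^\infty w\big(F_\theta(y+wr\theta)-F_\theta(y-wr\theta)\big)\varphi(w)\,dw ,
\]
and the Cauchy--Schwarz inequality gives
\begin{equation}
\label{eq:dir}
r^2\sum_\theta\int\frac{|\theta\cdot\nabla F'_\theta|^2}{F'_\theta}\le2\int_0^\infty w^2\mathsf H(w)^2\varphi(w)\,dw .
\end{equation}
Let $\bar F_\theta$ and $\bar F$ be the densities at scale $K_0r$. By Lemma \ref{lem:cov}, $\bar F_\theta$ is the convolution of $F'_\theta$ with a Gaussian measure. So \eqref{eq:dir} also holds with $\bar F_\theta$ in place of $F'_\theta$. Next,
\[
|\theta\cdot\nabla\log\bar F_\theta|^2\ge\tfrac12|\theta\cdot\nabla\log\bar F|^2-|\nabla_V\log(\bar F_\theta/\bar F)|^2,
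\]
and the hypothesis gives $\sum_\theta\bar F_\theta\,\theta\otimes\theta\ge\frac\lambda{2\Lambda}\bar F\Pi$. Combining these facts with \eqref{eq:excess} and \eqref{eq:H}, we find
\[
\frac\lambda{4\Lambda}D_V(K_0r)-(D^\Theta-D)(K_0r)\le C\int_{1/2}^1\Delta^\Theta(r,u)\,du .
\]
Integrate in $dr/r$, and use \eqref{eq:cost1} and \eqref{eq:cost2}.
\end{proof}

\subsection{Arbitrary spectral measures}

\begin{prop}[Entropy production for $s<1$]
\label{prop:nonlocal}
Let $\Theta$ be any random vector in the closed unit ball of $V$ such that $\EE[\Theta\otimes\Theta|X]\ge\frac\lambda\Lambda\Pi$. Set
\[
\Delta(r,w):=h(Y_r+\sigma wr\Theta)-h(Y_r),\qquad \cJ(r):=2\Lambda\int_0^\infty\Delta(r,w)\,\frac{dw}{w^{1+2s}} .
\]
There is a universal $c_0>0$ such that, for every $\eta>0$,
\begin{equation}
\label{eq:main}
\av{\cJ}\ge c_0\cD_V-\eta\,\cD-C_\eta ,
\end{equation}
where $C_\eta$ depends only on $\eta$ and the universal data.
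\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}[Approximation by labels]
For $j\ge1$, let $\Theta_j$ be obtained by rounding each coordinate of $\Theta$ towards zero to a multiple of $2^{-j}$. Let $\Theta_0=0$. Then $|\Theta_j|\le1$ and $|\Theta_j-\Theta|\le C2^{-j}$. The label $\Theta_j$ has at most $e^{Cj}$ values, and it determines $\Theta_{j-1}$. Write $D^j=D^{\Theta_j}$, and define $\Delta_j$ as $\Delta$, with $\Theta_j$ in place of $\Theta$.

We have $\Delta_j\to\Delta$ as $j\to\infty$. Indeed, for any bounded $V$-valued random vector $H$, the derivative of $u\mapsto h(X'+uH+Z_r)$ is at most $C\|H\|_\infty/r$ in absolute value, because the normalized Fisher information is bounded. Applying Lemma \ref{lem:two} to consecutive labels, we obtain
\[
|\Delta-\Delta_j|\le Cw^2\sum_{l>j}2^{-l}D^l .
\]
In particular $|\Delta|\le Cw^2$. Also $\Delta$ grows at most logarithmically in $w$, so the integral defining $\cJ$ converges. By \eqref{eq:cost1},
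\begin{equation}
\label{eq:quant}
\av{|\Delta-\Delta_j|(\cdot,w)}\le Cw^22^{-j}(\cD+j+1),\quad\forall j\ge0 .
\end{equation}
\end{step}

\begin{step}[Passage to a coarser scale]
Let $j\ge1$ and $K=2^j$. Put $H=\sigma wr\Theta_j$. By the definition of mutual information,
\[
\Delta_j=\Delta^{\Theta_j}+I(Y_r+H;\Theta_j)-I(Y_r;\Theta_j).
\]
Adding independent noise can only decrease information. Therefore, by the two bounds of Lemma \ref{lem:two} at scale $Kr$,
\[
I(Y_r+H;\Theta_j)\ge I(Y_{Kr}+H;\Theta_j)\ge I(Y_{Kr};\Theta_j)-2w^2K^{-2}D^j(Kr).
\]
We integrate in $dr/r$, and use Lemma \ref{lem:cost} and \eqref{eq:quant}. The result is
\begin{equation}
\label{eq:long}
\av{\Delta(\cdot,w)}\ge\av{\Delta^{\Theta_j}(\cdot,w)}-Cw^22^{-j}(\cD+j)-Cj^2 .
\end{equation}
\end{step}

\begin{step}[Integration over the length of the jump]
Let $w_0\in(0,1/2)$, and let $j_0$ be so large that $\EE[\Theta_{j_0}\otimes\Theta_{j_0}|X]\ge\frac\lambda{2\Lambda}\Pi$. For $w<w_0$ we use \eqref{eq:quant} with $j=0$. For $w_0\le w\le1$ we use \eqref{eq:long} with $j=j_0$. For $w>1$ we use \eqref{eq:long} with $j=j_0+\lceil2\log_2w\rceil$, so that $w^22^{-j}\le2^{-j_0}$. The terms $\Delta^{\Theta_j}$ are non-negative. We keep only those with $1/2\le w\le1$, and apply Lemma \ref{lem:gain} to them. Since $\int_1^\infty(1+\log w)^2w^{-1-2s}\,dw<\infty$, we obtain
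\[
\av{\cJ}\ge c_0\cD_V-C\big(w_0^{2-2s}+2^{-j_0}\big)\cD-C(w_0,j_0),
\]
with $c_0$ independent of $w_0$ and $j_0$. Taking $w_0$ small and $j_0$ large proves \eqref{eq:main}.\qedhere
\end{step}
\end{proof}

\section{The Green's measure}
\label{sec:Green}

\subsection{The entropy bound}

\begin{prop}[Uniform absolute continuity]
\label{prop:UI}
Let $X$ be a trajectory started at $(t_0,x_0)$, with $|x_0|\le1$. If $E\subset[t_0,t_0+2]\times\RR^n$ is a Borel set and $|E|\le\varepsilon\le1/2$, then
\[
\cG(E)\le C/\log(1/\varepsilon).
\]
\end{prop}

\begin{proof}
We may assume that $t_0=0$. We apply the notation of \S\ref{sec:first} to $X_t$, for $0\le t\le2$, and write $Y_r(t)$, $F_t$, $J_t$, $\cD(t)$ and $\cD_V(t)$.

\setcounter{step}{0}
\begin{step}[Evolution of the regularized density]
Use \eqref{eq:MP} with $\phi(t,x)=g_r(e^{tB}y-x)$. Both $\phi$ and $\cP\phi$ are bounded for $0\le t\le2$. Since $zg_r(z)=-\Gamma_r\nabla g_r(z)$ and $\tr B=0$, we have $Bz\cdot\nabla g_r=-\dv(B\Gamma_r\nabla g_r)$. It follows that $t\mapsto F_t(e^{tB}y)$ is positive and Lipschitz, and that
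\begin{equation}
\label{eq:FP}
\frac d{dt}F_t(e^{tB}y)=\big[-\dv(B\Gamma_r\nabla F_t)-\dv\beta_t+R_t\big](e^{tB}y),
\end{equation}
where
\[
\beta_t(y)=\EE[b(t,X_t)g_r(y-X_t)],\qquad R_t(y)=\EE[(L_{a(t,X_t)}g_r)(y-X_t)].
\]
We multiply \eqref{eq:FP} by $\Phi'(F_t(e^{tB}y))$, and integrate first in $t$ and then in $y$. As $\det e^{tB}=1$, the left-hand side gives $h(Y_r(2))-h(Y_r(0))$. We bound the three contributions on the right from below, for $r\le1$.
\end{step}

\begin{step}[The diffusion]
If $s=1$, then $R_t=\dv\dv G$, and its contribution at time $t$ is $r^{-2}\cJ_t(r)$, with $\cJ_t$ as in Lemma \ref{lem:local}.

Let $s<1$. Given $X_t$, let $\Theta$ have the law $a(t,X_t)/\Lambda$, completed to a probability measure by an atom at $0$. By \eqref{eq:A}, Proposition \ref{prop:nonlocal} applies. If $F_t^\rho$ is the density of $Y_r(t)+\sigma\rho\Theta$, then
\[
R_t=2\Lambda\int_0^\infty(F_t^\rho-F_t)\,\frac{d\rho}{\rho^{1+2s}} .
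\]
For $\rho\le\rho_1\le1$ we have $|F_t^\rho-F_t|\le\rho^2\,\EE g(\cdot-X_t)$, for some $g$ with Gaussian decay. By \eqref{eq:integrable}, these jumps contribute $O(\rho_1^{2-2s})$ when $r$ is fixed. For $\rho>\rho_1$ we use the pointwise inequality
\[
\Phi'(F_t)(F_t^\rho-F_t)\ge\Phi(F_t^\rho)-\Phi(F_t).
\]
By \eqref{eq:moment}, the $L^1$ norm of its right-hand side is $O(\log(2+\rho))$, so Fubini's theorem applies. Letting $\rho_1\to0$, we see that the contribution of $R_t$ is at least $r^{-2s}\cJ_t(r)$.

In both cases $\cJ_t$ satisfies \eqref{eq:main}, with a constant $c_0$ that does not depend on $\kappa$. We now fix $\kappa=\min(c_0,1)$, and from here on constants may depend on $\kappa$.
\end{step}

\begin{step}[The drift]
The first term in \eqref{eq:FP} contributes $-\tr(B\Gamma_rJ_t)$. By \eqref{eq:twist},
\begin{equation}
\label{eq:transport}
-r^{2s}\tr(B\Gamma_rJ_t)\ge c_1\kappa D(r)-\tfrac\kappa2D_V(r),
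\end{equation}
where $2c_1$ is the least eigenvalue of $\Gamma$. Thus the transport produces Fisher information in all directions, at the price of a term that the diffusion controls.

The second term contributes $-\EE[b(t,X_t)\cdot\nabla_V\log F_t(Y_r)]$. Let $b_r$ be a standard mollification of $b(t,\cdot)$ at scale $r$. Then
\[
|\dv b_r|\le Cr^{\alpha-1},\qquad \EE|b(t,X_t)-b_r(Y_r)|^2\le Cr^{2\alpha}.
\]
Also $\EE[b_r(Y_r)\cdot\nabla\log F_t(Y_r)]=-\int F_t\dv b_r$, and $\EE|\nabla_V\log F_t(Y_r)|^2\le Cr^{-2}$. So this contribution is at least $-Cr^{\alpha-1}$.
\end{step}

\begin{step}[Summation over scales]
For $p>0$ and $y\in\RR^n$ we have
\begin{equation}
\label{eq:Gibbs}
\Phi(p)\le np\log(2+|y|^2)+(2+|y|^2)^{-n}.
\end{equation}
With \eqref{eq:moment}, this gives $\int\Phi(F_t)^+\le C$. In particular $h(Y_r(2))\le C$, while $h(Y_r(0))=h(Z_r)\ge-C(1+\log(1/r))$. We multiply the entropy balance by $r^{2s}$, and integrate in $dr/r$ over $(r_0,1)$. Since $2s+\alpha-1>0$, we obtain from \eqref{eq:main} and \eqref{eq:transport} that
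\[
\int_0^2\Big((c_1\kappa-\eta)\cD(t)+\big(c_0-\tfrac\kappa2\big)\cD_V(t)\Big)dt\le C+2C_\eta .
\]
The choice $\eta=c_1\kappa/2$ gives $\int_0^2\cD(t)\,dt\le C$. By Lemma \ref{lem:cost},
\[
h(Y_{r_0}(t))\ge h(Y_1(t))-C\cD(t)\ge h(Z_1)-C\cD(t).
\]
Hence the density $F_t$ at scale $r_0$ satisfies
\[
\int_0^2\!\!\int F_t\log^+F_t\,dy\,dt\le C,
\]
uniformly in $r_0$. Splitting at the level $F_t=\varepsilon^{-1/2}$, we see that the integral of $F_t$ over any set of measure at most $2\varepsilon$ is at most $C/\log(1/\varepsilon)$. We apply this to an open set containing $E$, let $r_0\to0$, and use Fatou's lemma.\qedhere
\end{step}
\end{proof}

\subsection{Change of coordinates}
\label{subsec:coordinates}
When $s<1/2$ the drift grows under rescaling, so we follow its flow. Let $\xi:\RR\to\RR^n$ be an integral curve of $\nu$. Such curves pass through every point, by Peano's theorem. We do not need them to be unique. Let $\delta_r$ equal $r^{1+2si}$ on $V_i$. The \emph{cylinder} with axis $\xi$, central time $t_0$ and radius $r$ is
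\[
Q_r(\xi,t_0):=\big\{(t,x):|t-t_0|<r^{2s},\ |\delta_r^{-1}(x-\xi(t))|<1\big\}.
\]
Its measure is a constant times $r^d$, where $d=2s+\tr N$. For $r\le1$, the map
\begin{equation}
\label{eq:rescale}
(t,x)\mapsto\big(t',\,\xi(t')+\delta_rx\big),\qquad t'=t_0+r^{2s}t,
\end{equation}
takes $Q_1:=(-1,1)\times\cB_1$ onto this cylinder. It pulls $r^{2s}\cP$ back to an operator of the form \eqref{eq:P}, with the same $B$, with spectral measures in $\cA$, and with
\[
b^r(t,x)=r^{2s-1}\big(b(t',\xi(t')+\delta_rx)-b(t',\xi(t'))\big).
\]
Since $2s-1+\alpha>0$, the new operator satisfies (H1) and (H2) with the same constants. Trajectories correspond to trajectories.

In these coordinates any other integral curve $\zeta$ satisfies $|\dot\zeta|\le C(1+|\zeta|)$. By Gronwall's inequality, if two cylinders of the same radius $r\le1$ intersect, each is contained in the enlargement of the other to radius $Cr$. The usual proof of Vitali's lemma therefore applies:
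\begin{equation}
\label{eq:Vitali}
\parbox{0.85\textwidth}{every family of cylinders with radii at most $1/2$ has a countable disjoint subfamily $\{Q^i\}$ such that the union of the whole family has measure at most $C\sum_i|Q^i|$.}
\end{equation}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:Green}(a)]
Let $\varepsilon>0$ be a small universal constant, to be chosen. Let $E$ be an open set contained in a bounded time slab, and suppose that $|E|$ is at most $\varepsilon$ times the measure of a cylinder of radius $1/2$. For each $z\in E$, choose an axis through $z$. The density of $E$ in the cylinder of radius $r$ centered at $z$ is continuous in $r$, and equals one for small $r$. So it equals $\varepsilon$ for some radius $r_z\le1/2$. Call this cylinder $Q^z$, and let $E'=\bigcup_zQ^z$. By \eqref{eq:Vitali},
\[
|E'|\le C|E|/\varepsilon .
\]

We claim that $\cG(E)\le\frac12\cG(E')$. Let $E_0\subset E$ be compact. Cover it by finitely many of the cylinders concentric with the $Q^z$ and of half their radius. Let $\tau_1$ be the first time at which $(t,X_t)\in E_0$. Choose the first of these half cylinders containing $(\tau_1,X_{\tau_1})$. Let $r$ be the radius of the corresponding $Q^z$, and let $\tau_1'$ be the exit time from $Q^z$. Define $\tau_2,\tau_2',\dots$ by repeating this construction after $\tau_1'$.

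On $\{\tau_i<\infty\}$ we use (M1) and the coordinates \eqref{eq:rescale}. Proposition \ref{prop:UI} gives
\[
\EE\Big[\int_{\tau_i}^{\tau_i'}1_E(t,X_t)\,dt\,\Big|\,\cF_{\tau_i}\Big]\le\frac{Cr^{2s}}{\log(1/\varepsilon)} .
\]
In the same coordinates, apply \eqref{eq:MP} to a fixed $\phi\in C_c^2(Q_1)$ that equals one on the half cylinder. Since $|\cP\phi|\le C$ in $Q_1$, we get
\[
\EE[\tau_i'-\tau_i\,|\,\cF_{\tau_i}]\ge cr^{2s}.
\]
During $[\tau_i,\tau_i')$ the process stays in $E'$, and $\cG(E')<\infty$. As only finitely many radii occur, almost surely only finitely many $\tau_i$ are finite. So the intervals $[\tau_i,\tau'_i)$ contain all the time spent in $E_0$. Summing over $i$, we obtain $\cG(E_0)\le C\cG(E')/\log(1/\varepsilon)$. A small $\varepsilon$ and an exhaustion of $E$ by compact sets prove the claim.

Now let $E$ be a small open set in a slab of length two. We can repeat the construction $j$ times, with $j\ge c\log(1/|E|)-C$. Each repetition lengthens the slab by at most two, and $\cG$ gives each slab a mass at most its length. Hence
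\[
\cG(E)\le2^{-j}(2+2j)\le C|E|^{1/q_0},
\]
for a universal $q_0$. By outer regularity, the bound $\cG(E)\le C|E|^{1/q_0}$ holds for all Borel sets in a slab of length one. If $q>q_0$ and $\|f\|_{L^q}=1$, it follows that
\[
\int|f|\,d\cG\le1+C\int_1^\infty y^{-q/q_0}\,dy<\infty .\qedhere
\]
\end{proof}

\subsection{The lower bound}

\begin{lem}[Reaching a ball]
\label{lem:ball}
Let $R\ge1$ and $\varrho\in(0,1]$. There is $c(R,\varrho)>0$, depending otherwise only on the universal data, such that
\[
\PP(|X_{t_1}-x_1|<\varrho)\ge c(R,\varrho)
\]
for every trajectory started at $(t_0,x_0)$, whenever $|x_0|,|x_1|\le R$ and $1/R\le t_1-t_0\le R$.
\end{lem}

\begin{proof}
Constants in this proof may depend on $R$ and $\varrho$. Since the spaces $B^iV$ span $\RR^n$, the matrix $\int_0^{t_1-t_0}e^{uB}\Pi e^{uB^T}du$ is invertible. So, for a suitable $y$, the solution of
\[
\dot\zeta=B\zeta+\Pi e^{(t_1-t)B^T}y,\qquad \zeta(t_0)=x_0,
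\]
satisfies $\zeta(t_1)=x_1$ and $|\zeta|+|\dot\zeta|\le C$. Let $\tau$ be the first time at which $|\Pi(X_t-\zeta(t))|\ge\varrho'$. By (M2) and Gronwall's inequality, we can fix $\varrho'>0$ so small that $|X_t-\zeta(t)|<\varrho$ for $t<\tau$, $t\le t_1$. For such times, $|b(t,X_t)-\Pi\dot\zeta|\le C_1$.

Let $\psi(v)=(1-|v|^2/\varrho'^2)_+^3$ on $V$. We claim that, for a large constant $C_2$,
\begin{equation}
\label{eq:barrier}
L_a\psi-C_1|\nabla\psi|+C_2\psi\ge0\quad\hbox{on }\{\psi>0\},\quad\forall a\in\cA .
\end{equation}
It suffices to prove that $L_a\psi\ge C_1|\nabla\psi|$ near the sphere $|v|=\varrho'$, uniformly in $a$. If $s=1$, this holds because there $L_a\psi\ge c\psi^{1/3}-C\psi^{2/3}$ and $|\nabla\psi|\le C\psi^{2/3}$. Let $s<1$ and $|v|=\varrho'$. By \eqref{eq:A}, the directions with $(\theta\cdot v)^2\ge\frac\lambda{2\Lambda}|v|^2$ have $a$-measure at least $\lambda/2$. The line through $v$ in such a direction cuts a chord of definite length from the ball. Hence $L_a\psi(v)\ge c>0$, while $\nabla\psi(v)=0$. The functions $L_a\psi$ are equicontinuous, so the claim follows.

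By \eqref{eq:barrier}, the process $e^{C_2(t-t_0)}\psi(\Pi(X_t-\zeta(t)))$, stopped at $\tau$, is a submartingale on $[t_0,t_1]$. It starts at one and vanishes at $\tau$. Thus $\PP(\tau>t_1)\ge e^{-C_2R}$.
\end{proof}

The \emph{predecessor} of $Q=Q_r(\xi,t_0)$ is the cylinder $Q^-:=Q_{2r}(\xi,t_0-6r^{2s})$.

\begin{lem}[Sets of high density]
\label{lem:dense}
There are universal $\varepsilon_1,p_1\in(0,1)$ with the following property. Let $Q$ have radius at most one, and let $|E\cap Q|\ge(1-\varepsilon_1)|Q|$. Then, for every trajectory started in $Q^-$, there is a time $t$ such that $\PP((t,X_t)\in E)\ge p_1$.
\end{lem}

\begin{proof}
In the coordinates \eqref{eq:rescale} we have $Q=Q_1$, and the starting point lies in $(-10,-2)\times\cB_C$. Lemma \ref{lem:ball} gives $\cG(Q_1)\ge c$. Theorem \ref{thm:Green}(a) gives $\cG(Q_1\setminus E)\le c/2$ if $\varepsilon_1$ is small. So $\cG(E\cap Q_1)\ge c/2$, and we may take $p_1=c/4$.
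\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Green}(b)]
Let $\Omega^*=(3/2,7/2)\times\cB_2$, and let $r_*>0$ be small, to be chosen. Starting from $E_0=E$, we construct open sets $E_0\subset E_1\subset\dots\subset\Omega^*$ such that
\begin{equation}
\label{eq:ind}
\parbox{0.85\textwidth}{every trajectory started in $E_j$ visits $E$ with probability at least $p_1^j$.}
\end{equation}

Suppose that $E_j$ is given. Call a cylinder \emph{good} if $E_j$ has density at least $1-\varepsilon_1$ in it. For each $z\in E_j$, choose a cylinder contained in $E_j$, centered at $z$, of radius less than $r_*$. It is good. Pass repeatedly to the predecessor, and stop at the first cylinder that is not good or has radius at least $r_*$. Call it $Q^z$, and let $r_z<2r_*$ be its radius.

All cylinders in this chain have the same axis, and their radii double. Hence $z$ lies in the enlargement $\widehat Q^z$ of $Q^z$ to radius $Cr_z$. Moreover, $Q^z$ and its predecessor lie within Euclidean distance $Cr_*^{\min(1,2s)}$ of $z$.

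If some $Q^z$ is good, the construction ends. Otherwise we let $E_{j+1}=E_j\cup\bigcup_zQ^z$. Each $Q^z$ is the predecessor of a good cylinder, so Lemma \ref{lem:dense} and (M1) give \eqref{eq:ind} for $j+1$. The cylinders $\widehat Q^z$ cover $E_j$, and
\[
|\widehat Q^z\cap(E_{j+1}\setminus E_j)|\ge\varepsilon_1|Q^z|\ge c|\widehat Q^z| .
\]
By \eqref{eq:Vitali}, we have $|E_{j+1}|\ge(1+c_2)|E_j|$ with a universal $c_2>0$.

Choose $j_*$ such that $(1+c_2)^{j_*}\delta>|\Omega^*|$. Then choose $r_*$ so small that all cylinders met in $j_*$ steps, and their predecessors, lie in $\Omega^*$. The construction must end at some $j<j_*$, with a good cylinder $Q$ of radius at least $r_*$. By Lemma \ref{lem:ball}, a trajectory started in $[-1,1]\times\overline{\cB}_1$ is in $Q^-$ at the central time of $Q^-$ with probability at least $c(r_*)>0$. By (M1), Lemma \ref{lem:dense} and \eqref{eq:ind}, it visits $E$ with probability at least $c(r_*)p_1^{j_*}$.
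\end{proof}

\section{Regularity of solutions}
\label{sec:reg}
We fix a universal $q>\max(q_0,d/s)$. The next lemma supplies trajectories when $a$ is only measurable.

\begin{lem}[Reduction to continuous coefficients]
\label{lem:reduction}
Let $\Omega$ be bounded and open, let $u\in C_b^2$, and let $\varepsilon>0$. There is an operator $\widetilde\cP$ of the form \eqref{eq:P}, with the same drift and a weakly continuous $\tilde a:\RR^{n+1}\to\cA$, such that $|\widetilde\cP u|\le|\cP u|+\varepsilon$ in $\Omega$. The same holds with negative parts in place of absolute values.
\end{lem}

\begin{proof}
The functions $\partial_tu+\nu\cdot\nabla u+L_{a'}u$, for $a'\in\cA$, are equicontinuous on compact sets. So the infimum $g$ of their absolute values is continuous, and $g\le|\cP u|$. Each point of $\overline\Omega$ has a neighborhood on which a single $a'\in\cA$ gives an absolute value at most $g+\varepsilon$. Since $\cA$ is convex, we can combine these choices with a partition of unity. The proof for negative parts is the same.
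\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ABP}]
Take $\widetilde\cP$ from Lemma \ref{lem:reduction}, for negative parts. By (M3), it has a trajectory started at any $z\in\Omega$. Let $\tau$ be the exit time from $\Omega$. By (M2) and Theorem \ref{thm:Green}(a),
\[
u(z)=\EE u(\tau,X_\tau)-\EE\int^\tau\widetilde\cP u(t,X_t)\,dt\le\sup_{((0,1]\times\RR^n)\setminus\Omega}u+C\|f^++\varepsilon\|_{L^q(\Omega)} .
\]
Now let $\varepsilon\to0$.

In the stationary case we take $\tilde a$ independent of $t$, and start at time zero. By Lemma \ref{lem:ball} and (M1), the exit time from $U$ satisfies $\PP(\tau>j)\le(1-c)^j$. We apply Theorem \ref{thm:Green}(a) on each interval $[j,j+1]$, conditionally on $\{\tau>j\}$, and sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Holder}]
By Lemma \ref{lem:reduction}, we may assume that $a$ is weakly continuous. By homogeneity, we may assume that $|u|\le1/2$ and $\|f\|_{L^q(\Omega)}\le\varepsilon_0$, where $\varepsilon_0$ is a small universal constant.

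Fix $z_0=(t_0,x_0)\in(-1/2,1/2)\times\cB_{1/2}$, and an axis $\xi$ through $z_0$. There is a universal $\bar r\le1$ with $Q_{\bar r}(\xi,t_0)\subset\Omega$. Let $\bar c\le1$ be the constant in Theorem \ref{thm:Green}(b) for $\delta=|\cB_1|/2$. Set $\mu=1-\bar c/6$ and $r_j=\bar rK^{-j}$, where $K$ is large and in particular $K^s\ge2$. We prove by induction that
\begin{equation}
\label{eq:osc}
\osc_{Q_{r_j}(\xi,t_0)}u\le\mu^j .
\end{equation}
This is clear for $j=0$. Assume that it holds up to $j$.

Pass to the coordinates \eqref{eq:rescale} with $r=r_{j+1}$, and keep the name $\cP$ for the rescaled operator. Let $w=\mu^{-j}(u-m)$, where $m$ is the infimum of $u$ over $Q_{r_j}(\xi,t_0)$. Since $\mu\ge1/2$, the induction hypothesis and the bound $|u|\le1/2$ give
\[
0\le w\le1\ \hbox{ in }[-1,3]\times\cB_K,\qquad |w|\le2^l\ \hbox{ in }[-1,3]\times\cB_{K^{l+1}},\quad\forall l\ge1 .
\]
Also, since $2s-d/q\ge s$,
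\[
\|\cP w\|_{L^q([-1,3]\times\cB_K)}\le2^jr_{j+1}^{2s-d/q}\varepsilon_0\le\varepsilon_0 .
\]
One of the open sets $\{w>1/3\}$ and $\{1-w>1/3\}$ occupies at least half of $(2,3)\times\cB_1$. Replacing $w$ by $1-w$ if necessary, we assume that it is the first. The lower bounds $w\ge0$ and $w\ge-2^l$ are preserved by this replacement. Let $E$ be the part of $\{w>1/3\}$ in $(2,3)\times\cB_1$.

Take a trajectory started at $z\in Q_1$. Stop it at the first time $\tau$ at which it enters $\overline E$, leaves $\cB_K$, or reaches time $3$. By Theorem \ref{thm:Green}(b) and \eqref{eq:moment}, it stops in $\overline E$ with probability at least $\bar c-CK^{-s}$. By \eqref{eq:moment} again, $\PP(|X_\tau|\ge K^l)\le CK^{-sl}$. Using \eqref{eq:MP} and Theorem \ref{thm:Green}(a), we obtain
\[
w(z)\ge\frac13(\bar c-CK^{-s})-C\sum_{l\ge1}2^lK^{-sl}-C\varepsilon_0\ge\frac{\bar c}6,
\]
once $K$ is large and $\varepsilon_0$ is small. Hence the oscillation of $w$ on $Q_1$ is at most $\mu$. This proves \eqref{eq:osc} for $j+1$.

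Finally, $|\dot\xi|\le C$ near $t_0$. So, for $r\le\bar r$, the cylinder $Q_r(\xi,t_0)$ contains the Euclidean ball of radius $cr^{2+2k}$ about $z_0$. Thus \eqref{eq:osc} gives $|u(z)-u(z_0)|\le C|z-z_0|^\gamma$ with a universal $\gamma>0$.
\end{proof}

\appendix
\section{Coefficients that depend on the length of the jump}
In \S\ref{sec:second}, the same coefficient $a(t,x)$ governs the jumps at all scales, so the information it carries is spent only once. If a new coefficient is available at each scale, the maximum principle fails. Let $n=1$ and $0<s<1$, and consider
\[
Lu(x)=\int_0^\infty\big(u(x+\rho)+u(x-\rho)-2u(x)\big)\,a(x,\rho)\,\frac{d\rho}{\rho^{1+2s}} .
\]

\begin{prop}[Failure of the maximum principle]
\label{prop:counter}
Let $\varepsilon\in(0,1)$. There are constants $c,C>0$, operators $L_j$ as above with $|a_j-1|\le\varepsilon$, smooth bounded functions $u_j$, and sets $E_j\subset(-1,1)$ with $|E_j|\to0$, such that
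\[
L_ju_j\ge-C1_{E_j}\ \hbox{ in }(-1,1),\qquad u_j\le C/j\ \hbox{ outside }(-1,1),\qquad u_j(0)\ge c .
\]
\end{prop}

\begin{proof}
Let $K\ge3$ be an integer, let $\omega_i=K^i$, and let $I_i=[1/\omega_i,2/\omega_i]$. These intervals are disjoint. Define
\[
a_j(x,\rho)=1-\varepsilon\sum_{i=1}^j\cos(\omega_ix)1_{I_i}(\rho),\qquad w_j(x)=\frac1j\sum_{i=1}^j\omega_i^{-2s}\cos(\omega_ix).
\]
Let $m(d\rho)=2(1-\cos\rho)\rho^{-1-2s}d\rho$, a finite measure on $(0,\infty)$. A direct computation gives
\[
L_jw_j=\frac1j\sum_{i=1}^j\Big(-m((0,\infty))\cos(\omega_ix)+\varepsilon\sum_{l=1}^jm(\omega_iI_l)\cos(\omega_ix)\cos(\omega_lx)\Big).
\]
Thus $|L_jw_j|\le C$. Put $m_1=m([1,2])=m(\omega_iI_i)$. Choose $K$ so large that $m((0,2/K]\cup[K,\infty))\le m_1/4$. Then $\sum_{l\ne i}m(\omega_iI_l)\le m_1/4$.

By orthogonality on $(-\pi,\pi)$, the averages $\frac1j\sum_i\cos(\omega_ix)$ and $\frac1j\sum_i\cos^2(\omega_ix)$ converge in measure to $0$ and $1/2$. Hence $L_jw_j\ge\varepsilon m_1/8$ in $(-1,1)\setminus E_j$, where $|E_j|\to0$. Fix $\psi\in C_c^\infty((-1,1))$ with $\psi(0)>0$, so small in $C^2$ that $|L_j\psi|\le\varepsilon m_1/8$ for all $j$. Since $|w_j|\le C/j$ and $w_j(0)>0$, the functions $u_j=\psi+w_j$ have the required properties.
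\end{proof}

\end{document}
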